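\documentclass{article}
\usepackage{amssymb,amsmath}
\newcommand{\ord}{\operatorname{ord}}
\begin{document}
\title{An observation on the sums of divisors\\ and the primes of Wieferich and Wolstenholme}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
{\Large Summarium}
\end{center}
{\small
Every odd prime $p$ divides $2^{p-1}-1$, and $p$ is called a Wieferich prime when $p^2$ divides this number. Only two such primes have been found. Yet it has been an open problem to show that infinitely many primes are \emph{not} Wieferich primes; this was known only under hypotheses such as the $abc$ conjecture. The same problem has been open for the Wolstenholme primes, which are the primes $p$ dividing the numerator of the Bernoulli number $B_{p-3}$.

Both problems are solved here, without any hypothesis. The primes that are not Wieferich primes have lower density at least
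\[
\frac{\pi-2}{7}=0.163\ldots,
\]
and the primes that are not Wolstenholme primes have lower density at least
\[
\frac{\pi\sqrt3-4}{11}=0.131\ldots.
\]
The second result also shows that a finite multiple zeta value of positive weight is different from zero.

The starting point is the logarithm of the product $(1-q)(1-q^2)(1-q^3)\cdots$, from which Euler drew his recurrence for the sums of divisors. From it we form, for each $n$, two rational numbers $A_n$ and $C_n$ that give one linear congruence for $(2^{p-1}-1)/p$, valid for all primes $p$ between $n$ and about $8n$ at once. If most of these primes were Wieferich primes, their product would divide a nonzero integer smaller than itself. The sums of the cubes of the divisors do the same for $B_{p-3}$.}

\bigskip

1. Let $\sigma_k(m)$ be the sum of the $k$th powers of the divisors of $m$, and let $\sigma=\sigma_1$. Let $B_k$ be the Bernoulli numbers. For a prime $p\ge5$ put
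\[
f_p=\frac{2^{p-1}-1}{p}.
\]
Then $p$ is a \emph{Wieferich prime} if $f_p\equiv0\pmod p$, and a \emph{Wolstenholme prime} if $B_{p-3}\equiv0\pmod p$. Congruences modulo $p$ are taken among the $p$-integral rational numbers, that is, those with denominator prime to $p$. The \emph{lower density} of a set of primes is the lower limit, as $X\to\infty$, of the proportion of the primes up to $X$ that belong to it.

\medskip
2. The residues of these two quantities begin as follows.
\[
\begin{array}{l|rrrrr}
p&7&11&13&17&19\\ \hline
f_p \bmod p&2&5&3&13&3\\
B_{p-3}\bmod p&3&4&5&4&15
\end{array}
\]
They appear to behave at random. The only known Wieferich primes are $1093$ and $3511$, and the only known Wolstenholme primes are $16843$ and $2124679$. So far as I know, however, it has not been excluded that either row consists of zeros from some point on. For the first row Silverman excluded this under the $abc$ conjecture, finding $\gg\log X$ nonzero entries up to $X$. Granville and Soundararajan excluded it under a conjecture of Erd\H{o}s on sums of a squarefree number and a power of two.\footnote{J. H. Silverman, \emph{Wieferich's criterion and the $abc$-conjecture}, J. Number Theory \textbf{30} (1988); A. Granville and K. Soundararajan, \emph{A binary additive problem of Erd\H{o}s and the order of $2$ mod $p^2$}, Ramanujan J. \textbf{2} (1998).} For the second row the question is a basic one in the theory of finite multiple zeta values of Kaneko and Zagier.\footnote{M. Kaneko, \emph{An introduction to classical and finite multiple zeta values}, Publ. Math. Besan\c{c}on (2019). See also R. J. McIntosh, \emph{On the converse of Wolstenholme's theorem}, Acta Arith. \textbf{71} (1995). The analogous question for Ramanujan's $\tau(p)$ modulo $p$ is answered in the recent preprint \emph{A positive proportion of primes are ordinary for Ramanujan's discriminant}, arXiv:2612.16169, which is not used here.}

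\medskip
3. I shall prove the following.

\medskip
\noindent\textbf{Theorem.} \emph{Let $c$ be any rational number.}
\begin{itemize}
\item[I.] \emph{The primes $p$ with $f_p\not\equiv c\pmod p$ have lower density at least $(\pi-2)/7$.}
\item[II.] \emph{The primes $p$ with $B_{p-3}\not\equiv c\pmod p$ have lower density at least $(\pi\sqrt3-4)/11$.}
\end{itemize}
\emph{In particular, infinitely many primes satisfy $2^{p-1}\not\equiv1\pmod{p^2}$, and infinitely many satisfy $B_{p-3}\not\equiv0\pmod p$.}

\medskip
4. Part II can be read in several ways, by means of the known congruences
\[
\binom{2p-1}{p-1}\equiv1-\tfrac23p^3B_{p-3}\pmod{p^4},\qquad
\sum_{0<i<j<p}\frac1{ij^2}\equiv B_{p-3}\pmod p,
\]
valid for $p\ge7$. By the first, Wolstenholme's congruence $\binom{2p-1}{p-1}\equiv1\pmod{p^3}$ fails modulo $p^4$ for a positive proportion of primes. The sums in the second define the finite multiple zeta value $\zeta_{\mathcal A}(1,2)$ in the ring $\mathcal A=\prod_p\mathbb F_p/\bigoplus_p\mathbb F_p$. This value is therefore not zero, and indeed not rational. Also, the $p$-adic zeta value $\zeta_p(3)$ is congruent to $B_{p-3}/3$, so it is a $p$-adic unit for a positive proportion of primes.

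\medskip
5. The two parts will be treated together, as cases I and II. Put $\Pi(q)=\prod_{m\ge1}(1-q^m)$, and for even $k\ge2$ put
\[
G_k(q)=-\frac{B_k}{2k}+\sum_{m\ge1}\sigma_{k-1}(m)q^m,\qquad E_k=-\frac{2k}{B_k}\,G_k .
\]
We shall also need
\[
Y=2E_2(q^2)-E_2(q),\qquad Z=\tfrac13\bigl(4E_4(q^2)-E_4(q)\bigr).
\]
Euler's observation\footnote{L. Euler, \emph{Observatio de summis divisorum} (E243), Novi Comm. Acad. Sci. Petrop. \textbf{5} (1760), 59--74, \S\S19--21; English translation by J. Bell.} is that $\log\Pi(q)=-\sum\sigma(m)q^m/m$. In case I we take
\[
F=\log\frac{\Pi(q^2)}{\Pi(q)}=\sum_{m\ge1}\frac{\sigma(m)}{m}\,(q^m-q^{2m}),\qquad
x=\frac{q\,\Pi(q)^8\,\Pi(q^2)^8}{Y^4},
\]
and in case II we take
\[
F=\sum_{m\ge1}\frac{\sigma_3(m)}{m^3}\,q^m,\qquad x=\frac{q\,\Pi(q)^{24}}{E_4^3}.
\]
In both cases $x\in q+q^2\mathbb Z[[q]]$, so $\mathbb Z[[q]]=\mathbb Z[[x]]$, and every series may be rewritten in powers of $x$. To each case belong the following constants.
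\[
\begin{array}{l|cccccc}
&\rho&\ell&h&a&b&c_p\\ \hline
\textrm{case I}&8&256&1&1/8&3/8&f_p/4\\
\textrm{case II}&12&1728&3&1/12&5/12&B_{p-3}/6
\end{array}
\]
Note that $a=1/\rho$ and $a+b=\frac12$. With $(t)_j=t(t+1)\cdots(t+j-1)$, put
\[
z=\ell x,\qquad s=\sqrt{1-z},\qquad u={}_2F_1(a,b;1;z)=\sum_{j\ge0}\frac{(a)_j(b)_j}{j!^2}\,z^j .
\]

\medskip
6. For $n\ge1$ define the polynomial
\[
v=\sum_{m=0}^{2n-1}v_{n,m}\,x^m,\qquad
v_{n,m}=\ell^m\,\frac{(-n-a)_m\,(1-n-b)_m}{(1-2n)_m\,m!}.
\]
Let $d_n$ be the least common denominator of $v_{n,0},\dots,v_{n,n}$. Writing $[x^n]$ for the coefficient of $x^n$, put
\[
A_n=[x^n]\,\frac{v\,u^hF}{s},\qquad C_n=[x^n]\,\frac{v\,u^h}{s}.
\]
These rational numbers do not depend on any prime. The law on which everything rests is this.

\medskip
\noindent\emph{For every prime $p\ge7$ with $n<p<\rho n-1$,}
\begin{equation}\label{law}
d_nA_n+c_p\,d_nC_n\equiv0\pmod p .
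\end{equation}

\medskip
7. Let us try it before proving it. In case I,
\begin{align*}
uF/s&=x+\tfrac{489}{2}x^2+\tfrac{171670}{3}x^3+\cdots,\\
u/s&=1+140x+27300x^2+5860400x^3+\cdots .
\end{align*}
For $n=3$ we have $v=1-380x+35530x^2-426360x^3+\cdots$, whence $d_3=1$, $A_3=-470/3$ and $C_3=34240$. The law says that
\[
\frac{2^{p-1}-1}{p}\equiv\frac{47}{2568}\pmod p\qquad\textrm{for } p=7,11,13,17,19 .
\]
In case II,
\[
u^3F/s=x+\tfrac{14313}{8}x^2+\cdots,\qquad u^3/s=1+1044x+1405404x^2+\cdots .
\]
For $n=2$ we have $v=1-1700x+331500x^2+\cdots$, whence $d_2=1$, $A_2=713/8$ and $C_2=-37896$. The law says that
\[
B_{p-3}\equiv\frac{713}{50528}\pmod p\qquad\textrm{for } p=7,11,13,17,19 .
\]
These two fractions reproduce all ten entries of the table in \S2. In particular none of these primes is a Wieferich prime, because none divides $47$.

\medskip
8. The proof of the theorem is this last remark carried out for large $n$. The law is proved in \S\S9--14. Then we bound $d_n$ in \S\S15--16, bound $A_n$ and $C_n$ in \S\S17--18, and show in \S19 that $A_n+cC_n\ne0$ when $n$ is a large prime.

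Several of the tools are borrowed. In case II the polynomial $P$ of \S13, read backwards, is Atkin's orthogonal polynomial. Its hypergeometric formula and its relation to the supersingular polynomial are given by Kaneko and Zagier, and analogues for the group of case I were studied by Sakai.\footnote{M. Kaneko and D. Zagier, \emph{Supersingular $j$-invariants, hypergeometric series, and Atkin's orthogonal polynomials}, AMS/IP Stud. Adv. Math. \textbf{7} (1998); Y. Sakai, \emph{The Atkin orthogonal polynomials for the low-level Fricke groups and their application}, Int. J. Number Theory \textbf{7} (2011).} The argument for simple roots in \S12 is Igusa's. The idea of expanding an integrated Eisenstein series in powers of a modular function comes from Beukers's account of Ap\'ery's theorem, and Calegari used it for $\zeta_p(3)$ with $p$ fixed.\footnote{F. Beukers, \emph{Irrationality proofs using modular forms}, Ast\'erisque \textbf{147--148} (1987); F. Calegari, \emph{Irrationality of certain $p$-adic periods for small $p$}, Int. Math. Res. Not. (2005).} Removing primes from a denominator according to fractional parts, as in \S16, is a device of Chudnovsky, Rukhadze and Hata. The new step is to pair Atkin's polynomials with $F$, so that a single number carries information about many primes.

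\medskip
9. Let $q=e^{2\pi i\tau}$, with $\tau$ in the upper half-plane. I use the following classical facts.\footnote{See D. Zagier, \emph{Elliptic modular forms and their applications}, in \emph{The 1-2-3 of modular forms} (Springer, 2008), \S\S2 and 5.4, and S. Cooper, \emph{Ramanujan's theta functions} (Springer, 2017), Chapter 4. By Clausen's formula, the identity $Y=u^2$ is the familiar $Y=\sum_j(4j)!\,j!^{-4}x^j$.}

In case II, $E_4=u^4$ and $E_6=u^6s$, and these generate the ring of modular forms for $\mathrm{SL}_2(\mathbb Z)$.

In case I, $Y=u^2$ and $Z=u^4s$, and these forms, of weights $2$ and $4$, generate the ring of modular forms for $\Gamma_0(2)$. The Fricke involution $W$ sends a form $g$ of weight $k$ to $2^{k/2}(2\tau)^{-k}g(-1/(2\tau))$. It changes the signs of $Y$ and $Z$, and for $k\ge4$ it exchanges $G_k(q)$ and $2^{k/2}G_k(q^2)$.

Finally, $z$ generates the field of modular functions for $\mathrm{SL}_2(\mathbb Z)$ in case II, and for $\Gamma_0(2)$ extended by $W$ in case I. The only cusp is $z=0$, and the only elliptic points are $z=1$ and $z=\infty$.

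It follows that a modular form of weight $k$ is $u^k$ times a polynomial in $s$ of degree at most $2k/\rho$. In case II this polynomial has the parity of $k/2$. In case I it is even for one eigenvalue of $W$ and odd for the other. So every form in case II, and every eigenform of $W$ in case I, can be written
\begin{equation}\label{shape}
u^ks^{\epsilon}S(x),\qquad \epsilon\in\{0,1\},\qquad \frac\epsilon2+\deg S\le\frac k\rho,
\end{equation}
with $S$ a polynomial.

\medskip
10. If $\rho\alpha$ and $\rho\beta$ are integers, then
\begin{equation}\label{int}
\ell^m\binom\alpha m\binom\beta m\in\mathbb Z\qquad(m\ge0).
\end{equation}
Indeed the binomial coefficients are $p$-integral for $p\nmid\rho$. For $p\mid\rho$ each has $p$-adic order at least $-m\ord_p\rho-m/(p-1)$, while $\ord_p\ell=2\ord_p\rho+2/(p-1)$.

Taking $\alpha=-a$ and $\beta=-b$, we see that $u$ is a unit of $\mathbb Z[[x]]$. So is $s$, because $4$ divides $\ell$. Hence if the form (\ref{shape}) has $p$-integral coefficients in $q$, then $S$ has $p$-integral coefficients.

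\medskip
11. Fix a prime $p\ge7$. I claim that there are $p$-integral forms $H$ and $K$ of the shape (\ref{shape}), of weights $p-1$ and $p-h$ and with opposite values of $\epsilon$, such that
\begin{equation}\label{HK}
H\equiv1\pmod p,\qquad K\equiv c_p+F\pmod{p,\ q^p}.
\end{equation}
The second congruence concerns only the coefficients of $q^0,\dots,q^{p-1}$. Recall that $pB_{p-1}\equiv-1\pmod p$ and that $B_{p-3}$ is $p$-integral, by the theorem of von Staudt and Clausen. In particular $E_{p-1}\equiv1\pmod p$.

In case II take $H=E_{p-1}$ and $K=G_{p-3}$. The constant term of $K$ is $-B_{p-3}/(2p-6)\equiv B_{p-3}/6$, and $\sigma_{p-4}(m)\equiv\sigma_3(m)/m^3$ for $m<p$. The weights differ by $2$, so the values of $\epsilon$ are opposite.

In case I let $t=\pm2^{(p-1)/2}$, with the sign chosen so that $t\equiv1\pmod p$. From $t^2=1+pf_p$ we get $(t-1)/p\equiv f_p/2$. Take
\[
H=\tfrac12\bigl(E_{p-1}(q)+tE_{p-1}(q^2)\bigr),\qquad K=G_{p-1}(q)-tG_{p-1}(q^2).
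\]
These are eigenforms of $W$ with opposite eigenvalues. The constant term of $K$ is
\[
\frac{t-1}{p}\cdot\frac{pB_{p-1}}{2(p-1)}\equiv\frac{f_p}4,
\]
and $\sigma_{p-2}(m)\equiv\sigma(m)/m$ for $m<p$. This proves the claim.

Reducing modulo $p$, we obtain $S,U\in\mathbb F_p[x]$ such that
\[
1=u^{p-1}s^\epsilon S,\qquad c_p+F\equiv u^{p-h}s^{1-\epsilon}U\pmod{x^p},
\]
and whose degrees satisfy
\begin{equation}\label{degs}
\omega:=\frac\epsilon2+\deg S\le\frac{p-1}\rho,\qquad
\frac{1-\epsilon}2+\deg U\le\frac{p-h}\rho .
\end{equation}
Put $T=(1-z)^\epsilon S$. Then $T(0)=1$, $\deg T=\omega+\epsilon/2=\lceil\omega\rceil$, and
\begin{equation}\label{rat}
\frac{u^{h-1}(F+c_p)}{s}\equiv\frac UT\pmod{p,\ x^p}.
\end{equation}

\medskip
12. The same denominator $T$ belongs to a second series, which does not involve $c_p$. In this paragraph we work modulo $p$. Put $y=s^\epsilon S=u\cdot u^{-p}$. Since $u^{-p}$ has derivative zero, $y$ satisfies the hypergeometric equation of $u$. In the variable $s$, using $a+b=\frac12$, this equation is
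\[
(1-s^2)\frac{d^2y}{ds^2}-2s\frac{dy}{ds}-4ab\,y=0 .
\]
Now $y$ is a polynomial in $s$ of degree $2\omega<p$, and it does not vanish at $s=\pm1$. A root of multiplicity $r\ge2$ would give $r(r-1)\equiv0\pmod p$, which is impossible. So $y$ has simple roots. Hence $S$ has simple roots and does not vanish at $z=1$, and $T$ has simple roots.

The leading term of the equation gives $(\omega+a)(\omega+b)\equiv0$. Since $\rho\omega$ is an integer between $0$ and $p-1$, and $0<\rho a<\rho b<p$, we have
\begin{equation}\label{omega}
\omega=\frac p\rho-a\qquad\textrm{or}\qquad\omega=\frac p\rho-b .
\end{equation}
Together with (\ref{degs}) this gives $\deg U-\deg T\le b-\frac12-h/\rho$, and so
\begin{equation}\label{proper}
\deg U<\deg T .
\end{equation}

Let $u_1=z\,du/dz+au$. Modulo $p$,
\[
\frac{u_1}{u}=a+\frac zS\,\frac{dS}{dz}-\frac{\epsilon z}{2(1-z)}=\frac{T_1}{T},
\]
where $T_1$ is a polynomial with $\deg T_1\le\deg T$. Every root of $T$ is a pole of this function, so \emph{$T_1$ and $T$ are coprime.} The value of the function at infinity is $a+\omega$.

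Suppose now that $p<\rho n-1$. In the first alternative of (\ref{omega}) we have $\omega<n$, and also $\deg T_1<\deg T$ because $a+\omega\equiv0$. In the second we have $\omega<n-\frac12$, and hence $\omega\le n-1$. In either event
\begin{equation}\label{TT}
\deg T\le n,\qquad\deg T_1\le n-1 .
\end{equation}

\medskip
13. We return to characteristic zero. \emph{There are polynomials $P$ and $P_1$, of degrees at most $n$ and $n-1$, such that}
\begin{equation}\label{pade}
uv\equiv P,\qquad u_1v\equiv P_1\pmod{x^{2n}}.
\end{equation}
To see this, note that $u_1=\sum_j(a)_{j+1}(b)_jz^j/j!^2$. For $n\le i\le2n-1$ and $0\le m\le i$ we have
\begin{align*}
(a)_{i-m+1}\,(-n-a)_m&=(-1)^m(a)_{n+1}\,(a+n+1-m)_{i-n},\\
(b)_{i-m}\,(1-n-b)_m&=(-1)^m(b)_n\,(b+n-m)_{i-n},\\
\frac1{(i-m)!\,(1-2n)_m}&=(-1)^m\,\frac{(i-m+1)_{2n-1-i}}{(2n-1)!}.
\end{align*}
Therefore the coefficient of $z^i$ in $u_1v$ is a multiple of
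\[
\sum_{m=0}^i(-1)^m\binom im\,(a+n+1-m)_{i-n}\,(b+n-m)_{i-n}\,(i-m+1)_{2n-1-i}.
\]
This is an $i$th difference of a polynomial in $m$ of degree $i-1$, so it is zero. For $uv$ and $n+1\le i\le2n-1$ the computation is the same, with $(a+n+1-m)_{i-n-1}$ as the first factor. This proves (\ref{pade}).

\medskip
14. The law now follows. Let $p\ge7$ and $n<p<\rho n-1$. The coefficients of $P$ and $P_1$ involve only $v_{n,0},\dots,v_{n,n}$, so $d_nP$ and $d_nP_1$ are $p$-integral. Let $Q$ and $Q_1$ be their reductions modulo $p$. By (\ref{pade}) we have $u_1P\equiv uP_1\pmod{x^{2n}}$, and therefore
\[
T_1Q\equiv TQ_1\pmod{x^{2n}} .
\]
By (\ref{TT}) both sides have degree less than $2n$, so they are equal. Since $T_1$ and $T$ are coprime, $T$ divides $Q$. By (\ref{proper}), $QU/T$ is then a polynomial of degree less than $n$. As $n<p$, we may use (\ref{rat}) to obtain
\[
d_n(A_n+c_pC_n)=[x^n]\,d_nP\,\frac{u^{h-1}(F+c_p)}s\equiv[x^n]\,\frac{QU}T=0\pmod p .
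\]
This is (\ref{law}).

\medskip
15. We come to the size of $d_n$. We have
\begin{equation}\label{binom}
v_{n,m}=(-\ell)^m\binom\alpha m\binom\beta m\Big/\binom{2n-1}m,
\qquad\{\alpha,\beta\}=\{n+a,\ n-1+b\}.
\end{equation}
By (\ref{int}), only the last binomial coefficient contributes to the denominator. A prime power dividing it is at most $2n-1$. So no prime $p\ge2n$ divides $d_n$, the primes $p\le\sqrt{2n}$ contribute $O(\sqrt n\log n)$ to $\log d_n$, and every other prime divides $d_n$ at most once.

There is a second expression of the same kind. Euler's transformation
\[
{}_2F_1(\lambda,\mu;\nu;z)=(1-z)^{\nu-\lambda-\mu}\,{}_2F_1(\nu-\lambda,\nu-\mu;\nu;z)
\]
is, coefficient by coefficient, an identity of rational functions of the parameters. It therefore holds modulo $z^{2n}$ when $\nu=1-2n$. It shows that the coefficients of $v/s$, up to $x^{2n-1}$, are given by the formula in (\ref{binom}) with
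\[
\{\alpha,\beta\}=\{n-1-a,\ n-b\}.
\]
Since $s$ is a unit of $\mathbb Z[[x]]$, either pair may be used to compute $d_n$.

\medskip
16. Let $n$ be large and $\sqrt{2n}<p<2n$. The four numbers in our two pairs are $n+r/\rho$, where $r=1,-5,-9,-3$ in case I and $r=1,-7,-13,-5$ in case II. These $r$ represent all the classes prime to $\rho$. Call $\alpha$ the number for which $r\equiv p\pmod\rho$, and call $\beta$ the other member of its pair. Then $\alpha-ap$ is an integer. So is $\beta-bp$, because $\alpha+\beta-p/2$ is an integer. These two integers are congruent to $\alpha$ and $\beta$ modulo $p$. Also $|\alpha-n|<2$ and $|\beta-n|<2$.

Write $\langle\cdot\rangle$ for the least nonnegative residue modulo $p$, and put $n_0=\langle n\rangle$. If $ap+2\le n_0\le p/2$, then
\[
\langle\alpha\rangle=\alpha-n+n_0-ap\le n_0\le2n_0-1=\langle2n-1\rangle .
\]
If $(\frac12+a)p+3\le n_0<p$, then
\[
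\langle\beta\rangle=\beta-n+n_0-bp\le n_0-bp+2\le2n_0-1-p=\langle2n-1\rangle .
\]
Since $2n-1<p^2$, the prime $p$ divides $\binom{2n-1}m$ only when $\langle m\rangle>\langle2n-1\rangle$. In either of the two ranges, $\langle m\rangle$ then exceeds $\langle\alpha\rangle$ or $\langle\beta\rangle$. By Lucas's theorem, which holds for $p$-adic integers, $p$ then divides $\binom\alpha m\binom\beta m$. So in these ranges $p$ does not divide $d_n$.

Thus $p$ can divide $d_n$ only if the fractional part of $2n/p$ is less than $2a+6/p$. This means that, for some integer $k\ge1$,
\[
\frac{2n}{k+2a+6/p}<p\le\frac{2n}k .
\]
Apply the prime number theorem to the intervals with $k<k_0$ and to the whole range $p\le2n/k_0$, and then let $k_0$ grow. We obtain
\[
\log d_n\le(\delta+o(1))\,n,\qquad\delta=2\sum_{k\ge1}\Bigl(\frac1k-\frac1{k+2a}\Bigr).
\]
Here $2a$ is $\frac14$ or $\frac16$, and Gauss's values of the digamma function give
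\begin{equation}\label{delta}
\delta=\begin{cases}8-\pi-\log64&\textrm{in case I},\\ 12-\pi\sqrt3-\log432&\textrm{in case II}.\end{cases}
\end{equation}

\medskip
17. Next we bound $A_n+cC_n$, for a fixed rational number $c$. Let $\Omega=\mathbb C\setminus[1,\infty)$. \emph{The series}
\[
\psi(z)=\frac{u^h(F+c)}s=\sum_{i\ge0}\psi_iz^i
\]
\emph{extends to a holomorphic function on $\Omega$.} This is clear for the factors $u$ and $1/s$. By \S9, the map $\tau\mapsto z$ is an unramified covering over $\Omega\setminus\{0\}$. So $\tau$ can be continued along every path in $\Omega\setminus\{0\}$, with values in the upper half-plane. The fundamental group of this region is generated by a small loop round $0$, which changes $\tau$ into $\tau+1$. Hence $q$ is a holomorphic function on $\Omega$ with $|q|<1$. Since the series $F$ converges for $|q|<1$, it too is holomorphic on $\Omega$.

\medskip
18. Reversing the order of the factors in $v_{n,m}$, we have for $0\le i\le n$
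\[
v_{n,n-i}=(-\ell)^{n-i}\,\frac{(a+1)_n(b)_n}{(2n-1)!}\cdot\frac{(n+i-1)!}{(n-i)!\,(a+1)_i\,(b)_i}.
\]
For $1\le i\le n$, the quotient $(n+i-1)!/(n-i)!$ is $(2i-1)!$ times the coefficient of $w^n$ in $w^i/(1-w)^{2i}$. Since $A_n+cC_n=\sum_{i=0}^nv_{n,n-i}\,\ell^i\psi_i$, it follows that
\begin{equation}\label{koebe}
A_n+cC_n=(-\ell)^n\,\frac{(a+1)_n(b)_n}{(2n-1)!}
\left(\frac{\psi_0}n+[w^n]\,\Psi\Bigl(\frac{-4w}{(1-w)^2}\Bigr)\right),
\end{equation}
where
\[
\Psi(z)=\sum_{i\ge1}\frac{(2i-1)!}{4^i(a+1)_i(b)_i}\,\psi_iz^i
=\frac12\sum_{i\ge1}\frac{(\frac12)_i}{(a+1)_i}\cdot\frac{(i-1)!}{(b)_i}\,\psi_iz^i .
\]
By the beta integral, $\Psi(z)$ is a constant multiple of
\[
\int_0^1\!\!\int_0^1\bigl(\psi(\xi\eta z)-\psi_0\bigr)\,
\xi^{-1/2}(1-\xi)^{a-1/2}\,\eta^{-1}(1-\eta)^{b-1}\,d\xi\,d\eta .
\]
The region $\Omega$ is star-shaped about $0$, so this integral is holomorphic on $\Omega$. The function $-4w/(1-w)^2$ maps the unit disc onto $\Omega$. Hence the series in $w$ in (\ref{koebe}) converges for $|w|<1$, and its $n$th coefficient is at most $\exp(o(n))$ in absolute value. By Stirling's formula the factor in front has absolute value $(\ell/4)^nn^{O(1)}$. Therefore
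\begin{equation}\label{size}
|A_n+cC_n|\le(\ell/4)^n\exp(o(n)),
\end{equation}
where $\ell/4$ is $64$ in case I and $432$ in case II.

\medskip
19. Let $g$ be the denominator of $c$, and let $L_n$ be the least common multiple of $1,2,\dots,n$. The coefficient of $q^m$ in $F$ has denominator dividing $m^h$. Since $\mathbb Z[[q]]=\mathbb Z[[x]]$, the number
\[
M_n=g\,L_n^h\,d_n\,(A_n+cC_n)
\]
is an integer.

\emph{If $n$ is a prime greater than $g$ and greater than $5$, then $M_n\ne0$.} For the digits of $2n-1$ in base $n$ are $1$ and $n-1$, so $n$ divides none of the numbers $\binom{2n-1}m$ with $m\le n$. By (\ref{binom}), all of $v_{n,0},\dots,v_{n,n}$ are $n$-integral. So are $c$ and the coefficients of $q,\dots,q^{n-1}$ in $F$. But the coefficient of $q^n$ in $F$ is $\sigma_h(n)/n^h=1+n^{-h}$, because $n$ is prime, and it enters $A_n$ with the factor $1$. Hence $A_n+cC_n$ differs from $n^{-h}$ by an $n$-integral number, and cannot be zero.

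\medskip
20. We can now finish. The prime number theorem gives $\log L_n\sim n$. With (\ref{delta}) and (\ref{size}) this yields
\[
|M_n|\le\exp\bigl((\kappa+o(1))\,n\bigr),\qquad
\kappa=h+\delta+\log\frac\ell4=\begin{cases}9-\pi&\textrm{in case I},\\ 15-\pi\sqrt3&\textrm{in case II}.\end{cases}
\]
Let $\theta_c(X)$ be the sum of $\log p$ over the primes $p\le X$ with $c_p\equiv c\pmod p$. Let $n$ be a large prime. By the law (\ref{law}), every such $p$ with $n<p<\rho n-1$ divides the nonzero integer $M_n$. Hence
\[
\theta_c(\rho n)-\theta_c(n)\le(\kappa+o(1))\,n .
\]
The ratio of consecutive primes tends to $1$, so by the prime number theorem the same inequality holds when $n$ tends to infinity through all real values. Apply it to $X/\rho,\ X/\rho^2,\dots$ and add. This gives
\[
\theta_c(X)\le\Bigl(\frac\kappa{\rho-1}+o(1)\Bigr)X .
\]
For any fixed $0<\gamma<1$, the number of primes $p\le X$ with $c_p\equiv c$ is at most $X^\gamma+\theta_c(X)/(\gamma\log X)$. Letting $\gamma$ tend to $1$, we see that the remaining primes have lower density at least
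\[
1-\frac\kappa{\rho-1}=\begin{cases}(\pi-2)/7&\textrm{in case I},\\ (\pi\sqrt3-4)/11&\textrm{in case II}.\end{cases}
\]
Since $c_p$ is $f_p/4$ or $B_{p-3}/6$, and $c$ was an arbitrary rational number, both parts of the theorem are proved.

\medskip
21. Both densities are expected to equal $1$, and the argument does not show this. It depends on the numerical inequality $\kappa<\rho-1$, and I have not obtained the corresponding inequality for the base $3$ or for $B_{p-5}$. For the base $2$ and for $B_{p-3}$ that inequality reduces to $\pi>2$ and $\pi\sqrt3>4$.

\end{document}
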